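\documentclass[10pt]{amsart}

\usepackage{mathtools, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\title{Elementary classification of simple AF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We show that, for a large class of exact $C^*$-algebras of real rank zero, an isomorphism of ultrapowers acts on sequences of $K$-theory classes of nonstandard finite length. It follows that two unital, simple AF algebras are elementarily equivalent if and only if their dimension groups have the same weak second-order theory, and that elementarily equivalent irrational rotation algebras are isomorphic. This answers negatively the question of whether the first-order theory of an AF algebra is determined by that of its Elliott invariant. The answer is also negative for Kirchberg algebras.
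\end{abstract}

\maketitle

\section{Introduction}

Elliott's classification of AF algebras by their ordered $K_0$-groups (\cite{Elliott}) is the prototype for the classification theory of nuclear $C^*$-algebras. A basic problem in the model theory of $C^*$-algebras (see \cite{FHLRTVW}) is to find its first-order counterpart: when are two AF algebras elementarily equivalent, that is, when do they have isomorphic ultrapowers? In particular, is it enough that their Elliott invariants are elementarily equivalent?

Correspondences between the model theory of dimension groups and that of AF algebras were studied by Scowcroft (\cite{Scowcroft}). It was shown in \cite{Carlson} that elementarily equivalent UHF algebras are isomorphic and that this fails for AF algebras in general. The closest result to our problem is due to De Bondt, Vaccaro, Veli\v{c}kovi\'c, and Vignati (\cite{DVVV}). Working in infinitary logic, they proved that two unital AF algebras agree up to quantifier rank $\beta$ whenever their dimension groups agree up to quantifier rank $\omega \cdot \beta$. This hypothesis is far stronger than elementary equivalence. In this paper, we solve the first-order problem for unital, simple AF algebras.

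For a unital $C^*$-algebra $A$, write $K(A) = (K_0(A), K_0(A)^+, [1_A], K_1(A))$. The \emph{weak second-order theory} of $K(A)$ is the first-order theory of the structure obtained by adjoining $(\mathbb N, +, \cdot)$, the sets of finitely supported sequences in $K_0(A)$ and in $K_1(A)$, and the evaluation maps $(s, k) \mapsto s_k$. All AF algebras below are separable.

\begin{theorem}\label{thm:af}
	Two unital, simple AF algebras $A$ and $B$ are elementarily equivalent if and only if $K(A)$ and $K(B)$ have the same weak second-order theory.
\end{theorem}

For example, the subgroups $\mathbb Q$ and $\mathbb Q + \sqrt 2\, \mathbb Q$ of $\mathbb R$, with order unit $1$, are elementarily equivalent by quantifier elimination for divisible ordered abelian groups. Having rank one is a weak second-order property, so the corresponding AF algebras are not elementarily equivalent.

The irrational rotation algebras $A_\theta$ give a sharper illustration. The structures $K(A_\theta)$ all have the same first-order theory (see \cite{RobinsonZakon, Weispfenning}), and yet the theory of the $C^*$-algebra remembers the angle.

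\begin{theorem}\label{thm:rotation}
	For irrational $\theta$ and $\theta'$, the $C^*$-algebras $A_\theta$ and $A_{\theta'}$ are elementarily equivalent if and only if $\theta' \in \pm\theta + \mathbb Z$. Moreover, if $A$ is an irrational rotation algebra or a UHF algebra, then every separable, nuclear $C^*$-algebra which satisfies the UCT and is elementarily equivalent to $A$ is isomorphic to $A$.
\end{theorem}

In the purely infinite case, we do not obtain a complete description of elementary equivalence, but the first-order theory of the invariant is again insufficient.

\begin{theorem}\label{thm:kirchberg}
	There are unital UCT Kirchberg algebras $A$ and $B$ such that $K(A)$ and $K(B)$ are elementarily equivalent, but $A$ and $B$ are not.
\end{theorem}

Our strategy comes from the solution of the $C^*$-algebraic Tarski problem by Kunnawalkam Elayavalli and Schafhauser (\cite{KES}). They distinguish the reduced free group $C^*$-algebras by showing that $K_1$-classes, and the relations between them, have witnesses of uniformly bounded complexity. An isomorphism between ultrapowers of the algebras then induces an isomorphism between ultrapowers of the $K_1$-groups. We carry out this plan for a much larger invariant, namely $K$-theory together with all finite sequences in it. The result is the following theorem, which gives the hard direction of Theorem~\ref{thm:af}, as well as Theorem~\ref{thm:rotation}.

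\begin{theorem}\label{thm:main}
	Let $A$ be a separable, unital, simple, exact, infinite-dimensional $C^*$-algebra with real rank zero, stable rank one, and weakly unperforated $K_0$-group. If $B$ is an exact $C^*$-algebra which is elementarily equivalent to $A$, then $B$ is simple, and $K(A)$ and $K(B)$ have the same weak second-order theory.
\end{theorem}

Some hypothesis on $B$ is needed, as one sees by taking $B$ to be an ultrapower of $A$.

Let us describe the proof. In \cite{KES}, the quantity to be controlled is the length of a homotopy, and this is done with the trace-kernel extension. Here it is the length of a sequence, and we use property (T) instead. A sequence of projections $e_0, \ldots, e_n$ is stored in the single representation $\bigoplus_k \pi_k \otimes e_k$ of the finitely generated group $\mathbb Z^3 \rtimes \mathrm{SL}_3(\mathbb Z)$, where the $\pi_k$ are fixed finite-dimensional irreducible representations. An isomorphism of ultrapowers only turns this into an approximate representation in $B$. Nevertheless, the multiplicity of $\pi_k$ can be read off by tensoring with $\pi_k$ and evaluating the Kazhdan projection, and the error in doing so does not depend on $k$. Exactness of $B$ forces all but finitely many multiplicities to vanish, and the dilation of $\mathbb Z^3$ by $2$ shifts them. Together, these facts show that sums of the form $\sum_k M^k [e_k]$ are preserved. A variance computation then shows that the individual terms are preserved.

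The tension between property (T) and finite-dimensional approximation goes back to Wassermann (\cite{Wassermann}); see also \cite{ManuilovThomsen, Farah}. The estimate we need (Lemma~\ref{lem:exact}) is of a kind familiar from Pisier's work on quantum expanders (\cite{Pisier}). As far as we know, the idea of playing this finiteness against the dilation of $\mathbb Z^3$ inside a norm ultrapower originates in the recent negative solution of Kirchberg's embedding problem (\cite{OpenAI}), although no result from that paper is used here. The easier direction of Theorem~\ref{thm:af} is a first-order version of the argument in \cite{DVVV}. Finally, Theorem~\ref{thm:main} has an algebraic precedent in the work of Kharlampovich and Myasnikov (\cite{KM}), who recover the weak second-order theory of a free group from the first-order theory of its group algebra.

\section{Preliminaries}

We take $0 \in \mathbb N$, and $\omega$ denotes an ultrafilter on a set $I$. We write $A_\omega$ for the norm ultrapower of a $C^*$-algebra $A$ and $X_\omega$ for the ultrapower of a discrete structure $X$. By the Keisler--Shelah theorem (see \cite[Theorem~5.7]{BBHU}), $C^*$-algebras $A$ and $B$ are elementarily equivalent if and only if $A_\omega \cong B_\omega$ for some $\omega$. All group representations are unitary.

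Section~\ref{sec:lists} fixes terminology for sequences of nonstandard length. Section~\ref{sec:k-theory} collects what we need about the $K$-theory of ultrapowers, and Section~\ref{sec:group} introduces the representations used to store sequences.

\subsection{Internal lists}\label{sec:lists}

Let $X$ be a set with a distinguished element $0$. A \emph{list} in $X$ is a finitely supported function $\mathbb N \rightarrow X$. An \emph{internal list} in $X$ is an element $s = (s^i)_{i \in I}$ of the ultrapower of the set of lists. It defines a function
\begin{equation}
	\mathbb N_\omega \rightarrow X_\omega \colon k = (k_i)_i \mapsto s_k = (s^i_{k_i})_i,
\end{equation}
and we identify $s$ with this function, which determines it. The internal list with value $x \in X_\omega$ at $n \in \mathbb N_\omega$ and value $0$ elsewhere is written $x\delta_n$.

We will use \L o\'s's theorem without comment. Thus an internal list vanishes beyond some $n \in \mathbb N_\omega$, and first-order statements about the terms of given internal lists may be proved by induction over $\mathbb N_\omega$. When $X$ is an abelian monoid, it is given the algebraic preorder. Sums of internal lists and multiplication by elements of $\mathbb N_\omega$ are then defined coordinatewise. For an ordinary integer $M \geq 1$, put
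\begin{equation}
	m_M(s) = \sum_k M^k s_k \in X_\omega.
\end{equation}

\subsection{The $K$-theory of ultrapowers}\label{sec:k-theory}

Let $A$ be a unital $C^*$-algebra with Murray--von Neumann semigroup $V(A)$. Call $x \in V(A)_\omega$ \emph{bounded} if $x \leq r[1_A]$ for some $r \in \mathbb N$. Since projections and partial isometries in an ultraproduct lift, $V(A_\omega)$ is identified with the monoid of bounded elements of $V(A)_\omega$.

A \emph{partial unitary} over $A$ is a matrix $u$ over $A$ such that $u^*u = uu^*$ is a projection. It is \emph{equivalent} to $vuv^*$ whenever $v^*v = u^*u$. The equivalence classes form an abelian monoid $P(A)$ under direct sum, which contains $V(A)$. Write $|u| = [u^*u] \in V(A)$, and write $[u]_1 \in K_1(A)$ for the class of $u + 1 - u^*u$. Then $[u] = (|u|, [u]_1)$ defines an additive map from $P(A)$ to
\begin{equation}
	V_*(A) = \{ (x, g) \in V(A) \times K_1(A) : g = 0 \text{ if } x = 0 \}.
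\end{equation}
We identify $V(A)$ with $V(A) \times \{0\}$. Note that $[u] = [u']$ if $\|u - u'\| < 1/10$. A partial unitary $u$ in an ultraproduct $\prod_\omega M_{r_i}(A)$ lifts to a family of partial unitaries, so it has a class $[u] \in V_*(A)_\omega$, which depends only on the equivalence class of $u$. No bound on the $r_i$ is needed for this.

The $K_1$-statement in the next result is the real rank zero analogue of \cite[Corollary~4.2]{KES}.

\begin{proposition}\label{prop:transfer}
	Let $A$ be as in Theorem~\ref{thm:main}, let $B$ be a $C^*$-algebra, and let $\varphi \colon A_\omega \rightarrow B_\omega$ be an isomorphism. Then $B$ is unital with real rank zero and stable rank one. Both $V(A)$ and $V(B)$ are cancellative, have the Riesz refinement property, and satisfy the following.
	\begin{enumerate}
		\item[(V1)] Any two non-zero elements dominate a common non-zero element.
		\item[(V2)] For every $x$ and $N \geq 1$, there are $w' \leq w$ with $x = Nw + w'$.
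		\item[(V3)] If $N \geq 2$ and $Nx \leq (N-1)y$, then $x \leq y$.
	\end{enumerate}
	Further, $\varphi$ induces an isomorphism $\varphi_0$ between the bounded parts of $V(A)_\omega$ and $V(B)_\omega$ and an isomorphism $\varphi_1 \colon K_1(A)_\omega \rightarrow K_1(B)_\omega$.
\end{proposition}

\begin{proof}
	Being unital, having real rank zero, and having stable rank one are elementary properties (see \cite{FHLRTVW}). Stable rank one gives cancellation, and real rank zero then gives refinement by \cite{Zhang}.

	Let $e$ and $f$ be non-zero projections over $A$. By simplicity, there is a non-zero $a$ with $a = eaf$. Any non-zero projection in the hereditary subalgebra generated by $a^*a$ is subequivalent to both $e$ and $f$, so (V1) holds for $A$. By \cite[Theorem~5.8]{PereraRordam}, every element of $V(A)$ has the form $2y + 3y'$. Iterating, every $x$ has the form $\sum_j n_j y_j$ with all $n_j \geq N^2$. Each $n_j$ is a non-negative integer combination of $N$ and $N+1$, so $x = Ny + (N+1)y' = N(y + y') + y'$ for some $y$ and $y'$. This is (V2). In (V3), we may assume $x \neq 0$. Then $(N-1)(y - x) \geq x > 0$ in $K_0(A)$, and weak unperforation applies.

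	For fixed $N$, each of the three conditions holds for a unital $C^*$-algebra if and only if it holds for its ultrapower, because all witnesses are dominated by the given elements. So the conditions pass to $B$.

	It remains to see that $K_1(C_\omega) \rightarrow K_1(C)_\omega$ is bijective for $C = A, B$. By \cite[Theorem~2.10]{Rieffel87}, $K_1(C)$ is the group of components of the unitary group of $M_r(C)$ for every $r \geq 1$, which gives surjectivity. By \cite{Lin}, a unitary in the identity component is a limit of unitaries with finite spectrum, so it is within distance $1$ of some $e^{ih}$ with $h = h^*$ and $\|h\| \leq \pi$. This uniform bound gives injectivity.
\end{proof}

Conditions (V1)--(V3) hold in $V(A)_\omega$ and $V(B)_\omega$ with $N \in \mathbb N_\omega$. We will often use two consequences. First, if $x \neq 0$ and $N \in \mathbb N_\omega$, there is $w \neq 0$ with $Nw \leq x$. Second, by cancellation, if $w \neq 0$ and $Nw = N'w$, then $N = N'$.

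The map $\varphi_0$ sees only bounded elements, but this will be enough. Let $\Sigma(A) = \{x \in V(A) : x \leq [1_A]\}$, equipped with the constants $0$ and $[1_A]$ and the graph of addition. Let $L(A)$ be the structure consisting of $(\mathbb N, +, \cdot)$, $\Sigma(A)$, the group $K_1(A)$, the lists in $\Sigma(A)$ and in $K_1(A)$, and the evaluation maps.

\begin{lemma}\label{lem:scale}
	Let $A$ and $B$ be unital $C^*$-algebras with real rank zero and stable rank one. If $L(A)$ and $L(B)$ are elementarily equivalent, then $K(A)$ and $K(B)$ have the same weak second-order theory.
\end{lemma}

\begin{proof}
	Using a pairing function on $\mathbb N$, finitely supported arrays and lists of lists may be coded as lists. The statement that a list in $\Sigma(A)$ has sum $x \in \Sigma(A)$ is expressed by the existence of a list of partial sums. By refinement, every element of $K_0(A)^+ = V(A)$ is the sum of a list in $\Sigma(A)$, and two lists have the same sum if and only if they are the row sums and the column sums of a finitely supported array. Addition corresponds to interleaving lists, and $K_0(A)$ consists of formal differences. This interprets $K(A)$ and its lists in $L(A)$ by formulas which do not depend on $A$.
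\end{proof}

\subsection{A Kazhdan group and its dilation}\label{sec:group}

Let $\Gamma = \mathbb Z^3 \rtimes \mathrm{SL}_3(\mathbb Z)$, which has property (T) (see \cite{BHV}). Let $p \in C^*(\Gamma)$ be the Kazhdan projection. It is central, and it acts in every representation as the projection onto the invariant vectors. As $p$ is the norm limit of the powers of a lazy random walk operator, we may fix a finitely supported probability measure $\mu$ on $\Gamma$ with
\begin{equation}\label{eq:mu}
	\Big\| p - \sum_g \mu(g) g \Big\| < \frac1{100}.
\end{equation}

Define an injective endomorphism $\alpha$ of $\Gamma$ by $\alpha(v, g) = (2v, g)$. Its image has index $8$. For a representation $\tau$ of $\Gamma$, let $\Ind \tau$ be the representation of $\Gamma$ induced from the representation $\tau \circ \alpha^{-1}$ of $\alpha(\Gamma)$. Let $\partial\tau$ be obtained by restricting $\tau$ to the orthogonal complement of its invariant vectors and then composing with $\alpha$.

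\begin{lemma}\label{lem:reps}
	There are irreducible representations $\pi_k$ of $\Gamma$ for $k \in \mathbb N$, with $\pi_0$ trivial and $\dim \pi_k = 7 \cdot 8^{k-1}$ for $k \geq 1$, such that
	\begin{enumerate}
		\item $\Ind \pi_0 \cong \pi_0 \oplus \pi_1$, and $\Ind \pi_k \cong \pi_{k+1}$ for $k \geq 1$;
		\item $\pi_{k-1}$ is contained in $\partial \pi_k$ for $k \geq 1$;
		\item $\pi_k \circ \alpha^j$ has no non-zero invariant vectors for $j < k$, and $\pi_k \circ \alpha^k \cong \pi_0 \oplus \nu_k$, where $\nu_k$ has no non-zero invariant vectors and $\nu_k \circ \alpha = \nu_k$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $\lambda_k$ be the permutation representation on $\Gamma / \alpha^k(\Gamma) = (\mathbb Z / 2^k \mathbb Z)^3$. The characters of this finite group form an orthogonal basis of eigenvectors for $\mathbb Z^3$ with distinct eigencharacters. The group $\mathrm{SL}_3(\mathbb Z)$ permutes them and is transitive on those of a given order. So the characters of order exactly $2^k$ span an irreducible representation $\pi_k$ of the stated dimension, and $\lambda_k \cong \pi_0 \oplus \cdots \oplus \pi_k$.

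	Induction in stages gives $\Ind \lambda_k \cong \lambda_{k+1}$, which implies (1), and (2) follows by Frobenius reciprocity. Likewise, the dimension of the space of invariant vectors of $\pi_k \circ \alpha^j$ is the multiplicity of $\pi_k$ in $\lambda_j$. Since $\pi_k \circ \alpha^k$ is trivial on $\mathbb Z^3$, this proves (3).
\end{proof}

Exactness enters the proof of Theorem~\ref{thm:main} only through the following estimate.

\begin{lemma}[{cf.\ \cite{Wassermann, Pisier}}]\label{lem:exact}
	If $(b_g)_{g \in \Gamma}$ are contractions in an exact $C^*$-algebra, then
	\begin{equation}
		\limsup_{k \rightarrow \infty} \Big\| \sum_g \mu(g)\, b_g \otimes \pi_k(g) \Big\| \leq \frac1{10}.
	\end{equation}
\end{lemma}

\begin{proof}
	A faithful representation of an exact $C^*$-algebra is a point-norm limit of maps which factor through matrix algebras by completely positive contractions (see \cite[Theorem~3.9.1]{BrownOzawa}). As $\mu$ has finite support, we may therefore assume $b_g \in M_N(\mathbb C)$ for some $N$.

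	Let $H_k$ be the space of $\pi_k$. Identify $\mathbb C^N \otimes H_k$ with the Hilbert--Schmidt operators $\mathbb C^N \rightarrow H_k$, so that $b_g \otimes \pi_k(g)$ acts by $\xi \mapsto \pi_k(g) \xi b_g^{\mathrm t}$. Given unit vectors $\xi_1$ and $\xi_2$, use polar decompositions to write $\xi_j = a_j^{1/2} v_j c_j^{1/2}$, where $a_j = (\xi_j \xi_j^*)^{1/2}$, $c_j = (\xi_j^* \xi_j)^{1/2}$, and $v_j$ is a partial isometry. Then $\|a_j\|_2 = \|c_j\|_2 = 1$, and
	\begin{equation}
	\begin{aligned}
		|\Tr(\xi_2^* \pi_k(g) \xi_1 b_g^{\mathrm t})|
		&\leq \|a_2^{1/2} \pi_k(g) a_1^{1/2}\|_2 \, \|c_1^{1/2} b_g^{\mathrm t} c_2^{1/2}\|_2 \\
		&\leq \Tr\big(a_2 \pi_k(g) a_1 \pi_k(g)^*\big)^{1/2}.
	\end{aligned}
	\end{equation}
	The invariant vectors for conjugation by $\pi_k$ are the scalars. So the Cauchy--Schwarz inequality and \eqref{eq:mu} give
	\begin{equation}
		\Big| \sum_g \mu(g) \Tr(\xi_2^* \pi_k(g) \xi_1 b_g^{\mathrm t}) \Big|^2 \leq \frac{\Tr(a_1) \Tr(a_2)}{\dim \pi_k} + \frac1{100}.
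	\end{equation}
	Since $a_j$ has rank at most $N$, we have $\Tr(a_j) \leq N^{1/2}$, and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with the construction of multiplicities, which works for every unital, exact $C^*$-algebra and will be used again for Theorem~\ref{thm:kirchberg}. To keep track of $K_1$, we work with $\Gamma \times \mathbb Z$. Let $z$ be the generator of the second factor, and extend $\alpha$ by $\alpha(z) = z$. Representations of $\Gamma$ are extended by letting $z$ act trivially.

A \emph{representation over} a $C^*$-algebra $C$ is a possibly non-unital $^*$-homomorphism $\rho \colon C^*(\Gamma \times \mathbb Z) \rightarrow M_r(C)$ for some $r \in \mathbb N$. It is \emph{equivalent} to $v\rho(\,\cdot\,)v^*$ whenever $v^*v = \rho(1)$. Note that $\rho(pz)$ is a partial unitary. As before, define $\partial\rho(a) = \rho((1-p)\alpha(a))$.

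\begin{lemma}\label{lem:mult}
	Let $B$ be a unital, exact $C^*$-algebra. One can assign to each representation $\rho$ over $B_\omega$ an internal list $D(\rho)$ in $V_*(B)$ such that
	\begin{enumerate}
		\item $D$ is additive and is invariant under equivalence;
		\item the $V(B)$-component of $D(\rho)$ depends only on $\rho|_\Gamma$, and the $K_1(B)$-component vanishes if $\rho(z) = \rho(1)$;
		\item $D(\rho)_0 = [\rho(pz)]$;
		\item $D(\partial\rho)_k = D(\rho)_{k+1}$ for all $k \in \mathbb N_\omega$.
	\end{enumerate}
	In particular, $D(\rho) = 0$ whenever $\partial\rho$ is equivalent to $\rho$.
\end{lemma}

\begin{proof}
	For $g \in \Gamma \times \mathbb Z$, lift $\rho(g)$ to a family of contractions $\rho_i(g) \in M_r(B)$. Let $\tau = (\tau^i)_{i \in I}$ be any family of finite-dimensional representations of $\Gamma$. Tensoring with a unitary does not change norms, so $g \mapsto (\rho_i(g) \otimes \tau^i(g))_i$ defines a $^*$-homomorphism
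	\begin{equation}
		\rho \otimes \tau \colon C^*(\Gamma \times \mathbb Z) \rightarrow C_\tau = \prod_\omega \big( M_r(B) \otimes M_{\dim \tau^i}(\mathbb C) \big)
	\end{equation}
	which does not depend on the lifts. For $k = (k_i)_i \in \mathbb N_\omega$, write $\pi_k = (\pi_{k_i})_i$, and set
	\begin{equation}\label{eq:D}
		D(\rho)_k = [(\rho \otimes \pi_k)(pz)] \in V_*(B)_\omega.
	\end{equation}
	Properties (1), (2), and (3) are immediate.

	We claim that $D(\rho)$ is an internal list. For $i \in I$ and $k \in \mathbb N$, let
	\begin{equation}
		Y_{i,k} = \sum_{g \in \Gamma} \mu(g)\, \rho_i(gz) \otimes \pi_k(g).
	\end{equation}
	For every $k = (k_i)_i \in \mathbb N_\omega$, \eqref{eq:mu} shows that $(Y_{i, k_i})_i$ is at distance less than $1/100$ from $(\rho \otimes \pi_k)(pz)$. Hence for $\omega$-many $i$, the element $Y_{i, k_i}$ is at distance less than $1/100$ from a partial unitary. It follows that for $\omega$-many $i$, \emph{every} $Y_{i,k}$, $k \in \mathbb N$, is at distance less than $1/100$ from a partial unitary $u_{i,k}$. Indeed, otherwise we could choose a counterexample $k_i$ for $\omega$-many $i$. The class $[u_{i,k}]$ does not depend on the choice of $u_{i,k}$, and $D(\rho)_k = ([u_{i, k_i}])_i$ for all $k \in \mathbb N_\omega$. For fixed $i$, Lemma~\ref{lem:exact} gives $\|u_{i,k}\| < 1$, and so $u_{i,k} = 0$, for all large $k$. This proves the claim.

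	For (4), we first show that for every family $\tau$ as above,
	\begin{equation}\label{eq:frobenius}
		[(\rho \otimes \Ind \tau)(pz)] = [\beta(pz)], \qquad \text{where } \beta = (\rho \circ \alpha) \otimes \tau.
	\end{equation}
	Choose representatives $t_1 = 1, t_2, \ldots, t_8$ for $\Gamma / \alpha(\Gamma)$, and for $g \in \Gamma$, write $g t_a = t_{ga}\, \alpha(h(g, a))$. The non-zero entries of $(\rho \otimes \Ind \tau)(g) \in M_8(C_\tau)$ are the elements $\rho(g) \otimes \tau(h(g,a))$ in the positions $(ga, a)$. After conjugating by the diagonal matrix with entries $\rho(t_a)^* \otimes 1$, these entries become $\beta(h(g,a))$, while $z$ acts by $1_8 \otimes \beta(z)$. Represent $C_\tau$ faithfully on a Hilbert space. Taking $g \in \alpha(\Gamma)$ and $g = t_a$, we see that the $\Gamma$-invariant vectors of the conjugated representation are exactly the vectors $(\xi, \ldots, \xi)$ with $\beta(p)\xi = \xi$. So this representation sends $pz$ to $f \otimes \beta(pz)$ for a rank one projection $f \in M_8(\mathbb C)$, which proves \eqref{eq:frobenius}.

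	Now decompose $\rho$ into the summands $\rho' = \rho(p\,\cdot\,)$ and $\rho'' = \rho((1-p)\,\cdot\,)$. As $\Gamma$ acts trivially in $\rho'$ and $\pi_k(p) = 0$ for $k \geq 1$, the list $D(\rho')$ is supported at $0$. Also, $D(\rho'')_0 = 0$. Applying \eqref{eq:frobenius} to $\rho''$ and using Lemma~\ref{lem:reps}(1), we obtain
	\begin{equation}
		D(\partial\rho)_k = D(\rho'' \circ \alpha)_k = D(\rho'')_{k+1} = D(\rho)_{k+1}, \qquad k \in \mathbb N_\omega.
	\end{equation}
	The last assertion holds because a shift-invariant list is zero.
\end{proof}

Next we explain how lists are stored in representations. Let $A$ be a unital $C^*$-algebra. An internal list $s$ in $P(A)$ is \emph{$M$-bounded} if $m_M(|s|)$ is bounded. Suppose this holds, and let $\tau = (\tau_k)_{k \in \mathbb N}$ be a sequence of representations of $\Gamma$ with $\sup_k M^{-k} \dim \tau_k < \infty$. Represent each $s^i_k$ by a partial unitary $u_{i,k}$ with support projection $e_{i,k}$, and consider the representation over $A$ given by
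\begin{equation}
	g \mapsto \bigoplus_k \tau_k(g) \otimes e_{i,k} \quad (g \in \Gamma), \qquad z \mapsto \bigoplus_k \tau_k(1) \otimes u_{i,k}.
\end{equation}
There is $r \in \mathbb N$ such that, for $\omega$-many $i$, this is equivalent to a representation in $M_r(A)$. We obtain a representation $\langle \tau, s \rangle$ over $A_\omega$. Up to equivalence, it is well-defined, is additive in each variable, and satisfies
\begin{equation}\label{eq:code}
	\partial \langle \tau, s \rangle = \langle \partial\tau, s \rangle
	\qquad \text{and} \qquad
	\langle \tau, s \rangle(pz) = \sum_k \operatorname{rank}(\tau_k(p))\, s_k.
\end{equation}

For the rest of this section, let $A$ and $B$ be as in Theorem~\ref{thm:main}, fix an isomorphism $\varphi \colon A_\omega \rightarrow B_\omega$, and let $\varphi_* = (\varphi_0, \varphi_1)$ be given by Proposition~\ref{prop:transfer}. With $\pi = (\pi_k)_{k \in \mathbb N}$, define
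\begin{equation}
	\Phi(s) = D(\varphi \circ \langle \pi, s \rangle)
\end{equation}
for $8$-bounded internal lists $s$ in $P(A)$. The map $\Phi$ is additive. It takes lists in $V(A)$ to lists in $V(B)$, and on these it preserves the pointwise order. Define $\Psi$ in the same way from $\varphi^{-1}$. The next three lemmas use only exactness and the conclusions of Proposition~\ref{prop:transfer}, so they apply equally to $\Psi$.

\begin{lemma}\label{lem:moments}
	Let $M \geq 1$ be an integer.
	\begin{enumerate}
		\item If $s$ is a $16M$-bounded internal list in $P(A)$, then $\varphi_*([m_M(s)]) = m_M(\Phi(s))$.
		\item If $M \geq 16$ and $s$ is an $M$-bounded internal list in $V(A)$, then $\varphi_0(m_M(s)) \leq m_M(\Phi(s))$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	For (1), put
	\begin{equation}
		\tau_k = \bigoplus_{j=0}^k (\pi_k \circ \alpha^j)^{\oplus M^j} \qquad \text{and} \qquad \nu_k' = \nu_k^{\oplus M^{k+1}}.
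	\end{equation}
	These have dimension at most $M(16M)^k$. By Lemma~\ref{lem:reps}(3), $\tau_k(p)$ has rank $M^k$, $\partial\nu_k' = \nu_k'$, and
	\begin{equation}
		\tau_k \oplus \nu_k' \cong \pi_k \oplus (\partial\tau_k)^{\oplus M}.
	\end{equation}
	Let $t = D(\varphi \circ \langle \tau, s \rangle)$. By Lemma~\ref{lem:mult} and \eqref{eq:code}, we have $D(\varphi \circ \langle \nu', s \rangle) = 0$, and hence
	\begin{equation}
		t_0 = \varphi_*([m_M(s)]) \qquad \text{and} \qquad t_k = \Phi(s)_k + M t_{k+1}, \quad k \in \mathbb N_\omega.
	\end{equation}
	Induction gives $t_0 = \sum_{k < n} M^k \Phi(s)_k + M^n t_n$ for all $n \in \mathbb N_\omega$. Now take $n$ beyond the supports of $t$ and $\Phi(s)$.

	For (2), put instead $\tau_k = \bigoplus_{j=0}^k \pi_{k-j}^{\oplus M^j}$, which has dimension at most $2M^k$. Again $\tau_k(p)$ has rank $M^k$, and by Lemma~\ref{lem:reps}(2), $\tau_k$ is a direct summand of $\pi_k \oplus (\partial\tau_k)^{\oplus M}$. With $t$ defined as before, $t_0 = \varphi_0(m_M(s))$ and $t_k \leq \Phi(s)_k + Mt_{k+1}$. The same induction applies.
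\end{proof}

A priori, $\Phi$ might spread a list supported at one point over many positions. This is ruled out by the invertibility of $\varphi$ and the fact that a distribution with variance zero is a point mass.

\begin{lemma}\label{lem:sigma}
	There is a bijection $\sigma \colon \mathbb N_\omega \rightarrow \mathbb N_\omega$ such that
	\begin{enumerate}
		\item if $y \in V(A)_\omega$, $n \in \mathbb N_\omega$, and $2^{10n} y$ is bounded, then $\Phi(y\delta_n) = \varphi_0(y) \delta_{\sigma(n)}$;
		\item if $s$ is a $2^{14}$-bounded internal list in $P(A)$, then $\Phi(s)_{\sigma(k)} = \varphi_*([s_k])$ for all $k \in \mathbb N_\omega$.
	\end{enumerate}
	The corresponding bijection for $\Psi$ is $\sigma^{-1}$.
\end{lemma}

\begin{proof}
	Let $y$ and $n$ be as in (1), with $y \neq 0$. By Lemma~\ref{lem:moments}(1), $\Phi(y\delta_n)$ is $64$-bounded and has sum $\varphi_0(y)$. A second application shows that $t = \Psi(\Phi(y\delta_n))$ satisfies $m_M(t) = M^n y$ for $M = 1, 2, 4$. So in $K_0(A)_\omega$,
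	\begin{equation}
		\sum_k (2^k - 2^n)^2\, t_k = m_4(t) - 2^{n+1} m_2(t) + 4^n m_1(t) = 0.
	\end{equation}
	As all the terms lie in the positive cone, $t$ is supported at $n$.

	Suppose $0 \neq w \leq \Phi(y\delta_n)_l$ for some $l \in \mathbb N_\omega$. Then $w\delta_l$ is $64$-bounded and $\Psi(w\delta_l) \leq t$, so $\Psi(w\delta_l)$ is supported at $n$. Lemma~\ref{lem:moments}(1), with $M = 1$ and $M = 2$, yields
	\begin{equation}\label{eq:back}
		\Psi(w\delta_l) = \varphi_0^{-1}(w)\delta_n \qquad \text{and} \qquad \varphi_0^{-1}(2^l w) = 2^n \varphi_0^{-1}(w).
	\end{equation}
	If $\Phi(y\delta_n)$ is non-zero at both $l$ and $l'$, then by (V1), the same $w$ can be used for both. This gives $2^l w = 2^{l'} w$, so $l = l'$. Hence $\Phi(y\delta_n) = \varphi_0(y)\delta_l$ for a unique $l$.

	For each $n$, some non-zero $y$ as above exists by (V2). Since $\Phi$ preserves order, $l$ does not change when $y$ is replaced with a smaller non-zero element, so $l$ is independent of $y$ by (V1). Setting $\sigma(n) = l$ gives (1). Let $\sigma'$ be the map obtained in this way from $\Psi$. Choosing $w$ in \eqref{eq:back} with $2^{10l} w$ bounded shows that $\sigma'(\sigma(n)) = n$. By symmetry, $\sigma' = \sigma^{-1}$.

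	For (2), suppose first that $s$ is a list in $V(A)$. Then $\Phi(s)$ is $2^{10}$-bounded by Lemma~\ref{lem:moments}(1). Since $s_k\delta_k \leq s$ and $\Phi(s)_{\sigma(k)} \delta_{\sigma(k)} \leq \Phi(s)$, part (1) for $\Phi$ and for $\Psi$ gives
	\begin{equation}
		s_k \leq \varphi_0^{-1}\big(\Phi(s)_{\sigma(k)}\big) \leq \Psi(\Phi(s))_k, \qquad k \in \mathbb N_\omega.
	\end{equation}
	The internal lists $s$ and $\Psi(\Phi(s))$ have the same sum by Lemma~\ref{lem:moments}(1), so these inequalities are equalities.

	For general $s$, fix $k$ and write $s = s_k\delta_k + s'$ with $s'_k = 0$. By Lemma~\ref{lem:mult}(2) and the previous case, the $V(B)$-component of $\Phi(s')$ vanishes at $\sigma(k)$, and that of $\Phi(s_k\delta_k)$ vanishes elsewhere. By the definition of $V_*(B)$, the same holds for the $K_1(B)$-components. Therefore, $\Phi(s)_{\sigma(k)} = m_1(\Phi(s_k\delta_k)) = \varphi_*([s_k])$.
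\end{proof}

Lemma~\ref{lem:sigma}(2) applies only to lists whose terms decay quickly. We will reach all lists in $\Sigma(A)$ by dividing them by a large element of $\mathbb N_\omega$, and the next lemma allows us to multiply back.

\begin{lemma}\label{lem:multiply}
	Let $n \in \mathbb N_\omega$, $N = 2^{10n}$, and $N' = 2^{10\sigma(n)}$. If $y \in V(A)_\omega$ and $Ny$ is bounded, then $\varphi_0(Ny) = N'\varphi_0(y)$.
\end{lemma}

\begin{proof}
	Put $x = \varphi_0(Ny)$. Lemmas~\ref{lem:moments}(2) and~\ref{lem:sigma}(1), applied to $y\delta_n$ with $M = 2^{10}$, give $x \leq N'\varphi_0(y)$. The same argument for $\Psi$ gives $\varphi_0^{-1}(N'v) \leq N\varphi_0^{-1}(v)$ whenever $v \in V(B)_\omega$ and $N'v$ is bounded. Consequently,
	\begin{equation}\label{eq:bootstrap}
		\text{if $v \leq \varphi_0(y)$ and $N'v$ is bounded, then $N'v \leq x$.}
	\end{equation}
	Use (V2) to write $\varphi_0(y) = N'w + w'$ with $w' \leq w$. Put $v_j = jw$ for $j \leq N'$ and $v_{N'+1} = \varphi_0(y)$. If $j \leq N'$ and $N'v_j \leq x$, then $N'v_{j+1} \leq x + \varphi_0(y)$ is bounded, so $N'v_{j+1} \leq x$ by \eqref{eq:bootstrap}. The condition $N'v_j \leq x$ is first-order in $j$, so induction gives $N'\varphi_0(y) \leq x$.
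\end{proof}

We can now assemble $\sigma$, $\varphi_0$, and $\varphi_1$ into an isomorphism $L(A)_\omega \rightarrow L(B)_\omega$. What must be checked is that they take internal lists to internal lists and that $\sigma$ preserves the arithmetic operations.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let $s$ be an internal list in $\Sigma(A)$ vanishing beyond $l \in \mathbb N_\omega$. Choose $n \in \mathbb N_\omega$ such that $N = 2^{10n} > \sum_{k \leq l} 2^{14k}$. By (V2), there are internal lists $w' \leq w$ in $V(A)$ with $s = Nw + w'$. Since $Nw_k \leq [1_A]$ for all $k$ and $w$ vanishes beyond $l$, we have
	\begin{equation}
		N\, m_{2^{14}}(w) \leq (N-1)[1_A].
	\end{equation}
	So $w$ and $w'$ are $2^{14}$-bounded by (V3). Lemmas~\ref{lem:sigma}(2) and~\ref{lem:multiply} now give
	\begin{equation}
		\varphi_0 \circ s \circ \sigma^{-1} = 2^{10\sigma(n)} \Phi(w) + \Phi(w'),
	\end{equation}
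	which is an internal list. By symmetry, $s \mapsto \varphi_0 \circ s \circ \sigma^{-1}$ is a bijection from the internal lists in $\Sigma(A)$ to those in $\Sigma(B)$.

	By Lemmas~\ref{lem:moments}(1) and~\ref{lem:sigma}(1), we have $\varphi_0(2^n y) = 2^{\sigma(n)}\varphi_0(y)$ whenever $2^{10n}y$ is bounded. Fix $a, b \in \mathbb N_\omega$, and choose $y \neq 0$ with $2^{10(a + b + ab)} y \leq [1_A]$. Then
	\begin{equation}
		2^{\sigma(a+b)}\varphi_0(y) = \varphi_0(2^a 2^b y) = 2^{\sigma(a)} 2^{\sigma(b)} \varphi_0(y).
	\end{equation}
	So $\sigma$ is additive. Being bijective, it also preserves $0$, $1$, and the order. Let $s_k = 2^{ak}y$ for $k \leq b$, with $s_k = 0$ otherwise, and let $t = \varphi_0 \circ s \circ \sigma^{-1}$. For $k \leq b$, we have $t_{\sigma(k)} = 2^{\sigma(ak)}\varphi_0(y)$. Hence $t_0 = \varphi_0(y)$ and $t_{j+1} = 2^{\sigma(a)} t_j$ for $j < \sigma(b)$. Since $t$ is internal, induction gives $t_{\sigma(b)} = 2^{\sigma(a)\sigma(b)}\varphi_0(y)$. Thus $\sigma(ab) = \sigma(a)\sigma(b)$.

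	At this point, we know that $L(A)$ and $L(B)$ satisfy the same sentences not involving $K_1$. By simplicity and refinement, for every non-zero $x \in \Sigma(A)$, there is a list of elements dominated by $x$ whose sum is $[1_A]$. So the same holds for $B$, and every non-zero projection in $B$ is full. As $B$ has real rank zero, it is simple.

	Finally, let $g$ be an internal list in $K_1(A)$ vanishing beyond $l$. Choose $y \neq 0$ with $\big(\sum_{k \leq l} 2^{14k}\big) y \leq [1_A]$. Every non-zero corner of $A$ is full and has stable rank one, so its unitaries represent all of $K_1(A)$. Hence there is an internal list $s$ in $P(A)$, vanishing beyond $l$, with $[s_k] = (y, g_k)$ for $k \leq l$. By Lemma~\ref{lem:sigma}(2), $\varphi_1 \circ g \circ \sigma^{-1}$ is the $K_1(B)$-component of $\Phi(s)$, and so it is an internal list. Since $B$ is simple, the same argument applies to $\varphi^{-1}$. Therefore, $L(A)_\omega \cong L(B)_\omega$, and Lemma~\ref{lem:scale} completes the proof.
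\end{proof}

\section{Proof of Theorems~\ref{thm:af}, \ref{thm:rotation}, and~\ref{thm:kirchberg}}

One direction of Theorem~\ref{thm:af} is contained in Theorem~\ref{thm:main}. For the other, which does not require simplicity, the point is that a finite-dimensional subalgebra of an AF algebra is described up to unitary equivalence by a list in the $K_0$-group.

\begin{proof}[Proof of Theorem~\ref{thm:af}]
	Suppose $A$ and $B$ are elementarily equivalent. If $A$ is finite-dimensional, then $A \cong B$, and otherwise Theorem~\ref{thm:main} applies.

	For the converse, define a \emph{frame} for a unital AF algebra $A$ to be a pair $(n, x)$, where $n = (n_1, \ldots, n_l)$ is a tuple of positive integers, $x = (x_1, \ldots, x_l)$ is a tuple of non-zero elements of $K_0(A)^+$, and $\sum_j n_j x_j = [1_A]$. Put $F_n = \bigoplus_j M_{n_j}(\mathbb C)$. There is a unital embedding $\iota_{n,x} \colon F_n \rightarrow A$ taking the minimal projections of the $j$th summand to projections of class $x_j$, and it is unique up to unitary equivalence (see \cite{Elliott}).

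	Consider the formulas built from norms of $^*$-polynomials over $\mathbb Q(i)$ using rational constants, rational linear combinations, maxima, and suprema over the unit ball. The sentences of this form determine the theory of a $C^*$-algebra (see \cite[Section~6]{BBHU}). We claim that for every such formula $\psi$, the relation
	\begin{equation}\label{eq:truth}
		\psi^A(\iota_{n,x}(a)) > q
	\end{equation}
	is defined in $K(A)$ by a weak second-order formula which does not depend on $A$. Here $(n,x)$ ranges over frames, $q$ over $\mathbb Q$, and $a$ over tuples of contractions in $F_n$ with entries in $\mathbb Q(i)$. The data $n$, $a$, and $q$ are coded by natural numbers.

	We use induction on $\psi$. If $\psi$ is the norm of a $^*$-polynomial $f$, then \eqref{eq:truth} says $\|f(a)\| > q$. This relation is recursively enumerable and hence is definable in $(\mathbb N, +, \cdot)$. The connectives are handled by quantifying over rational numbers.

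	Suppose $\psi = \sup_y \psi'(\,\cdot\,, y)$. For a matrix $T$ of non-negative integers with $n' = Tn$, let $\iota_T \colon F_n \rightarrow F_{n'}$ be the standard block diagonal map with multiplicity matrix $T$. Then \eqref{eq:truth} holds if and only if there are a frame $(n', x')$, a matrix $T$ with $n' = Tn$ and $x = T^{\mathrm t} x'$, and a contraction $b \in F_{n'}$ with entries in $\mathbb Q(i)$ such that
	\begin{equation}
		(\psi')^A\big(\iota_{n',x'}(\iota_T(a)), \iota_{n',x'}(b)\big) > q.
	\end{equation}
	Indeed, this condition is sufficient because $\iota_{n',x'} \circ \iota_T$ is unitarily equivalent to $\iota_{n,x}$. It is necessary because $\iota_{n,x}(F_n)$ is the first term of an increasing sequence of finite-dimensional subalgebras with dense union, and its inclusion into any later term has the form $\iota_T$ for a suitable choice of matrix units. This proves the claim.

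	Applying the claim to sentences shows that the weak second-order theory of $K(A)$ determines the theory of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
	The algebra $A_\theta$ is a simple A$\mathbb T$ algebra of real rank zero (\cite{ElliottEvans}). Its ordered $K_0$-group is $\mathbb Z + \theta\mathbb Z \subseteq \mathbb R$ with order unit $1$, and $K_1(A_\theta) \cong \mathbb Z^2$ (\cite{PimsnerVoiculescu, Rieffel81}). So Theorem~\ref{thm:main} applies when $A$ is an irrational rotation algebra or an infinite-dimensional UHF algebra; the case of matrix algebras is trivial. Let $B$ be exact and elementarily equivalent to $A$. We show $K(B) \cong K(A)$.

	The action of $\mathbb Z$ on an abelian group is definable using lists of partial sums. Hence $K_0(B)$ is totally ordered and Archimedean, and we may regard it as a subgroup of $\mathbb R$ with $[1_B] = 1$. If $A$ is UHF, then $K_1(B) = 0$ and $K_0(B)$ has rank one. So $K_0(B) \subseteq \mathbb Q$. As the same integers divide $1$ in $K_0(A)$ and in $K_0(B)$, these groups are equal.

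	Suppose $A = A_\theta$, where we may assume $0 < \theta < 1$. Being free abelian of rank two is a weak second-order property, so $K_1(B) \cong \mathbb Z^2$. Likewise, for all rational $q$ and $q'$ with $0 < q < \theta < q' < 1$, there is $x \in (q, q')$ with $K_0(B) = \mathbb Z \oplus x\mathbb Z$. At most two $x \in (0,1)$ satisfy this last equation, so one of them is $\theta$. Thus $K(B) \cong K(A)$. Taking $B = A_{\theta'}$ gives $\mathbb Z + \theta'\mathbb Z = \mathbb Z + \theta\mathbb Z$, that is, $\theta' \in \pm\theta + \mathbb Z$. Conversely, this condition implies $A_{\theta'} \cong A_\theta$.

	Now assume $B$ is separable and nuclear and satisfies the UCT. It is unital and simple by Theorem~\ref{thm:main}. The algebra $A$ is $\mathcal Z$-stable (see \cite{TomsWinter}), and hence so is $B$, since $\mathcal Z$-stability is preserved by elementary equivalence among separable $C^*$-algebras (see \cite{FHLRTVW}). Both algebras are exact and have real rank zero, so their traces correspond bijectively to the states on their $K_0$-groups (see \cite[Section~1.1]{Rordam}). Unital, simple, separable, nuclear, $\mathcal Z$-stable $C^*$-algebras satisfying the UCT are classified by $K$-theory and traces (see \cite[Theorem~A]{CGSTW}), so $B \cong A$.
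\end{proof}

For Kirchberg algebras, the variance argument of Lemma~\ref{lem:sigma} is unavailable, as the $K_0$-group carries no order. However, Lemma~\ref{lem:mult} alone is enough to recognize the $2$-primary torsion.

\begin{proof}[Proof of Theorem~\ref{thm:kirchberg}]
	Let $G = \mathbb Z[1/2]/\mathbb Z$. Let $A$ and $B$ be the unital UCT Kirchberg algebras with $K_0(A) \cong G$ and $K_0(B) \cong G \oplus \mathbb Q$, for which the $K_1$-group and the class of the unit vanish (see \cite{Rordam}). The positive cones are the whole $K_0$-groups, and $G$ and $G \oplus \mathbb Q$ are elementarily equivalent by \cite{Szmielew}. So $K(A)$ and $K(B)$ are elementarily equivalent.

	Suppose $\varphi \colon A_\omega \rightarrow B_\omega$ is an isomorphism. By \cite{Cuntz}, the non-zero elements of $V(A)$ map bijectively onto $K_0(A)$ and are dominated by $[1_A]$, and the same holds for $B$. So all boundedness conditions are automatic, and $\varphi$ induces an isomorphism $\varphi_0 \colon V(A)_\omega \rightarrow V(B)_\omega$. Choose $x \in V(A)_\omega$ such that $\varphi_0(x)$ has the constant class $(0,1) \in (G \oplus \mathbb Q)_\omega$. Every element of $G$ has order a power of $2$, so there is $n \in \mathbb N_\omega$ such that $y = 2^{n+1}x$ vanishes in $K_0(A)_\omega$. Then $y + y = y$ in $V(A)_\omega$. By additivity, every term of $D(\varphi \circ \langle \pi, y\delta_n \rangle)$ vanishes in $K_0(B)_\omega$.

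	Put $\tau_k = \bigoplus_{j=0}^k (\pi_k \circ \alpha^j)^{\oplus 2^{k-j}}$. By Lemma~\ref{lem:reps}(3), $\tau_k(p)$ has rank one, and
	\begin{equation}
		\partial\tau_k \oplus \pi_k^{\oplus 2^{k+1}} \cong \tau_k^{\oplus 2} \oplus \nu_k.
	\end{equation}
	Pair both sides with $x\delta_n$, compose with $\varphi$, and apply Lemma~\ref{lem:mult}. The second summand on each side contributes zero in $K_0(B)_\omega$. So the image $t$ of $D(\varphi \circ \langle \tau, x\delta_n \rangle)$ in $K_0(B)_\omega$ satisfies $t_0 = (0,1)$ and $t_{k+1} = 2t_k$ for all $k \in \mathbb N_\omega$. By induction, $t_k = (0, 2^k) \neq 0$ for all $k \in \mathbb N_\omega$, which is impossible for an internal list.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHV}
B.~Bekka, P.~de~la Harpe, and A.~Valette, \emph{Kazhdan's property (T)}, New Math. Monogr., vol.~11, Cambridge Univ. Press, 2008.

\bibitem{BBHU}
I.~Ben~Yaacov, A.~Berenstein, C.~W. Henson, and A.~Usvyatsov, \emph{Model theory for metric structures}, London Math. Soc. Lecture Note Ser., vol.~350, Cambridge Univ. Press, 2008, pp.~315--427.

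\bibitem{BrownOzawa}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math., vol.~88, Amer. Math. Soc., 2008.

\bibitem{Carlson}
K.~Carlson, E.~Cheung, I.~Farah, A.~Gerhardt-Bourke, B.~Hart, L.~Mezuman, N.~Sequeira, and A.~Sherman, \emph{Omitting types and AF algebras}, Arch. Math. Logic \textbf{53} (2014), 157--169.

\bibitem{CGSTW}
J.~R. Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{Cuntz}
J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. (2) \textbf{113} (1981), 181--197.

\bibitem{DVVV}
B.~De~Bondt, A.~Vaccaro, B.~Veli\v{c}kovi\'c, and A.~Vignati, \emph{Games on AF-algebras}, Int. Math. Res. Not. IMRN (2023).

\bibitem{Elliott}
G.~A. Elliott, \emph{On the classification of inductive limits of sequences of semisimple finite-dimensional algebras}, J. Algebra \textbf{38} (1976), 29--44.

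\bibitem{ElliottEvans}
G.~A. Elliott and D.~E. Evans, \emph{The structure of the irrational rotation $C^*$-algebra}, Ann. of Math. (2) \textbf{138} (1993), 477--501.

\bibitem{Farah}
I.~Farah, \emph{The Calkin algebra, Kazhdan's property (T), and strongly self-absorbing $C^*$-algebras}, arXiv:2208.12301.

\bibitem{FHLRTVW}
I.~Farah, B.~Hart, M.~Lupini, L.~Robert, A.~Tikuisis, A.~Vignati, and W.~Winter, \emph{Model theory of $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{271} (2021), no.~1324.

\bibitem{KM}
O.~Kharlampovich and A.~Myasnikov, \emph{What does a group algebra of a free group ``know'' about the group?}, Ann. Pure Appl. Logic \textbf{169} (2018), 523--547.

\bibitem{KES}
S.~Kunnawalkam~Elayavalli and C.~Schafhauser, \emph{Negative resolution to the $C^*$-algebraic Tarski problem}, arXiv preprint, March 2025.

\bibitem{Lin}
H.~Lin, \emph{Exponential rank of $C^*$-algebras with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. \textbf{114} (1993), 1--11.

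\bibitem{ManuilovThomsen}
V.~Manuilov and K.~Thomsen, \emph{On the lack of inverses to $C^*$-extensions related to property T groups}, arXiv:math/0501412.

\bibitem{OpenAI}
OpenAI, \emph{An explicit obstruction to nuclear norm-ultrapower embeddings}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{PereraRordam}
F.~Perera and M.~R{\o}rdam, \emph{AF-embeddings into $C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{217} (2004), 142--170.

\bibitem{PimsnerVoiculescu}
M.~Pimsner and D.~Voiculescu, \emph{Exact sequences for $K$-groups and Ext-groups of certain cross-product $C^*$-algebras}, J. Operator Theory \textbf{4} (1980), 93--118.

\bibitem{Pisier}
G.~Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. \textbf{16} (2014), 1183--1219.

\bibitem{Rieffel81}
M.~A. Rieffel, \emph{$C^*$-algebras associated with irrational rotations}, Pacific J. Math. \textbf{93} (1981), 415--429.

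\bibitem{Rieffel87}
M.~A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory \textbf{17} (1987), 237--254.

\bibitem{RobinsonZakon}
A.~Robinson and E.~Zakon, \emph{Elementary properties of ordered abelian groups}, Trans. Amer. Math. Soc. \textbf{96} (1960), 222--236.

\bibitem{Rordam}
M.~R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci., vol.~126, Springer, 2002, pp.~1--145.

\bibitem{Scowcroft}
P.~Scowcroft, \emph{Some model-theoretic correspondences between dimension groups and AF algebras}, Ann. Pure Appl. Logic \textbf{162} (2011), 755--785.

\bibitem{Szmielew}
W.~Szmielew, \emph{Elementary properties of Abelian groups}, Fund. Math. \textbf{41} (1955), 203--271.

\bibitem{TomsWinter}
A.~S. Toms and W.~Winter, \emph{$\mathcal Z$-stable ASH algebras}, Canad. J. Math. \textbf{60} (2008), 703--720.

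\bibitem{Wassermann}
S.~Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. (2) \textbf{134} (1991), 423--431.

\bibitem{Weispfenning}
V.~Weispfenning, \emph{Elimination of quantifiers for certain ordered and lattice-ordered abelian groups}, Bull. Soc. Math. Belg. S\'er. B \textbf{33} (1981), 131--155.

\bibitem{Zhang}
S.~Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory \textbf{24} (1990), 209--225.

\end{thebibliography}

\end{document}
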